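# Positive sectional curvature on Eschenburg spaces beyond Eschenburg's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kerin proved that every Eschenburg space admits quasi-positive curvature, and that the exceptional cohomogeneity one space $E_0$ admits almost positive curvature. We prove that $E_0$ admits strictly positive sectional curvature. We prove the same for infinitely many other Eschenburg spaces, none of which is homeomorphic to any of Eschenburg's positively curved examples.

## 1. Introduction

For $p,q\in\mathbb Z^3$ with $\sum p_i=\sum q_i$, let $E_{p,q}$ be the quotient of $G=\mathrm{SU}(3)$ by the circle action
$$z\star A=\operatorname{diag}(z^{p_1},z^{p_2},z^{p_3})\,A\,\operatorname{diag}(z^{q_1},z^{q_2},z^{q_3})^{-1}.$$
The action is free exactly when $\gcd(p_1-q_i,p_2-q_j)=1$ for all $i\ne j$. In that case $E_{p,q}$ is an *Eschenburg space*. Its diffeomorphism type is unchanged by permuting either triple, exchanging the triples, negating both, or translating both by the same integer.

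A nonnegatively curved metric is *quasi-positively curved* if all planes at some point have positive curvature. It is *almost positively curved* if this holds on an open dense set of points.

### Previous results

Eschenburg [E] proved that $E_{p,q}$ admits positive curvature if
$$q_i\notin[\min p,\max p]\ \text{ for all } i,\quad\text{or the same holds with $p$ and $q$ exchanged.}\tag{E}$$
Wilking [W] constructed almost positive curvature on the exceptional Aloff–Wallach space $W_{1,-1}$. Kerin [K, Theorem A] proved that all Eschenburg spaces admit quasi-positive curvature, and that
$$E_0=E_{(1,1,0),(0,0,2)}$$
admits almost positive curvature. He also obtained almost positive curvature on the orbifolds whose ordered weights satisfy $q_1<q_2=p_1<p_2\le p_3<q_3$ [K, Theorem C].

DeVito and Johnson [DJ] determined the curvature type of all of Eschenburg's metrics and showed that Wilking's metric gives no further almost positive examples of cohomogeneity two. As they record, $E_0$ and $W_{1,-1}$ were the only Eschenburg spaces outside (E) known to admit even almost positive curvature. DeVito and Sherman [DS] extended quasi-positivity to all Bazaikin spaces. DeVito and West [DW] found almost positively curved generalized Eschenburg spaces in dimensions $4n-1\ge 11$.

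In 2026, positive curvature was constructed on $S^2\times S^2$ [BH], on $S^2\times S^3$ [GFL], and on various other products of spheres and exotic spheres. To my knowledge, (E) has remained the only known criterion for positive curvature on an Eschenburg space.

### New results

**Theorem 1.** *The space $E_0$ admits a metric of positive sectional curvature.*

Thus all the cohomogeneity one Eschenburg spaces $E_{(1,1,n),(0,0,n+2)}$ admit positive curvature. The space $E_0$ has the integral cohomology ring of $S^2\times S^5$. It is not homotopy equivalent to any Eschenburg space satisfying (E); see Section 5.

**Theorem 2.** *There is $\delta>0$ with the following property. Let $n,l$ be coprime integers with $|l|<\delta n$, with $n+l$ odd and $3\nmid n$. Then*
$$M_{n,l}=E_{(n+l,\;n-l,\;0),\,(2l,\;-2l,\;2n)}$$
*is a manifold admitting positive sectional curvature. Infinitely many of these manifolds, of pairwise distinct homotopy types, are not homeomorphic to any Eschenburg space satisfying* (E).

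Theorem 1 is the case $(n,l)=(1,0)$. The method also gives a three-parameter family.

**Theorem 3.** *There are $\delta'>0$ and an open cone $\mathcal O\subset\mathbb R^3$, containing all $(n,l,0)$ with $0<l<\delta'n$, such that the orbifold*
$$E_{(n-l,\;n+l,\;0),\,(-2l,\;j,\;2n+2l-j)}$$
*admits positive sectional curvature for every integer point $(n,l,j)\in\mathcal O$. Infinitely many of these actions are free and violate* (E).

For $j=0$ these orbifolds are among those of [K, Theorem C]. We do not treat all Eschenburg spaces, and we make no claim about Bazaikin spaces.

### Method

The flat planes of Kerin's metric are tangent to totally geodesic flat tori, so no variation can make them all positive to first order (cf. [S]). We work at second order. Higher-order perturbation of Cheeger metrics is the method of [BH]. The idea of gaining a positive second-order term from the Gauss equation is used in [GFL].

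In our setting the curvature upstairs vanishes to fourth order in some directions transverse to the set of horizontal flat planes. We construct an explicit perturbation whose first variation vanishes to sufficiently high order in those directions. Its second variation is positive on most of the flat planes. An auxiliary Cheeger deformation and two further tensors deal with the rest.

## 2. The background metric

Let $K=\mathrm S(\mathrm U(2)\times \mathrm U(1))$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, orthogonally for $\langle U,U'\rangle=-\frac12\operatorname{tr}(UU')$. We identify tangent vectors of $G$ with elements of $\mathfrak g$ by left translation. We use the Eschenburg metric
$$g=\tfrac12\langle\,,\rangle|_{\mathfrak k}+\langle\,,\rangle|_{\mathfrak p}.$$
For left-invariant fields, the Koszul formula gives
$$\nabla_UU'=\begin{cases}\frac12[U,U']&U,U'\in\mathfrak k\ \text{ or }\ U,U'\in\mathfrak p,\\ \frac34[U,U']&U\in\mathfrak k,\ U'\in\mathfrak p,\\ \frac14[U,U']&U\in\mathfrak p,\ U'\in\mathfrak k.\end{cases}$$

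Write $\kappa_g(U,U')=R(U,U',U',U)$ for the unnormalized sectional curvature, and put
$$C_1=[U_{\mathfrak k},U'_{\mathfrak k}],\qquad C_2=[U_{\mathfrak p},U'_{\mathfrak p}],\qquad C_3=[U_{\mathfrak k},U'_{\mathfrak p}]+[U_{\mathfrak p},U'_{\mathfrak k}].$$
The map $(A,k)\mapsto Ak^{-1}$ is a Riemannian submersion from the bi-invariant $G\times K$ to $(G,g)$. The horizontal lift of $U$ is $(U_{\mathfrak p}+\frac12U_{\mathfrak k},-\frac12U_{\mathfrak k})$. O'Neill's formula gives, with norms taken in $\langle\,,\rangle$,
$$\kappa_g(U,U')=\tfrac1{40}|C_1|^2+\tfrac58\left|C_2+\tfrac25C_1\right|^2+\tfrac1{16}|C_3|^2.\tag{1}$$

### Adapted frames

Let $e_1,e_2,e_3$ be the standard basis of $\mathbb C^3$. Given $k\in K$, put $f_j=ke_j$ and $E_{ij}=f_if_j^*$. Define
$$\begin{gathered}Y=i(-2E_{11}+E_{22}+E_{33}),\qquad W=i(E_{22}-E_{33}),\\ X=E_{23}-E_{32},\qquad X'=i(E_{23}+E_{32}),\\ N(a,b)=aE_{21}+bE_{31}-\bar aE_{12}-\bar bE_{13}\qquad(a,b\in\mathbb C).\end{gathered}$$
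Then $Y,W,N(a,0)\in\mathfrak k$ and $X,X',N(0,b)\in\mathfrak p$. The vector $Y$ commutes with $X,X',W$, and
$$[X,X']=2W,\quad [W,X]=2X',\quad [Y,N(a,b)]=N(3ia,3ib),\quad [X,N(a,b)]=N(b,-a).$$
Consequently
$$\begin{gathered}\nabla_YN(a,b)=N\left(\tfrac{3i}2a,\tfrac{9i}4b\right),\qquad \nabla_XN(a,b)=N\left(\tfrac12b,-\tfrac14a\right),\\ \nabla_XW=-\tfrac12X',\qquad\nabla_XX'=W.\end{gathered}\tag{2}$$
Also $\nabla_Y$ annihilates $X,X',W,Y$, and $\nabla_X$ annihilates $X,Y$.

For $A\in G$ put $v=A^{-1}e_3$, so that $dv(U)=-Uv$. We use its coordinates in both bases:
$$v=\sum v_jf_j=\sum w_je_j,\qquad r^2=|v_2|^2+|v_3|^2.$$
Call $(A,k)$ a **core pair** if $r=0$. The core pairs form a compact set.

The circle action defining $E_0$ is generated by
$$V=i(I-vv^*-2e_3e_3^*)=W+i(E_{11}-vv^*).$$
Hence
$$V=W+O(r),\qquad g(V,X)=O(r^2),\qquad g(V,Y)=-\tfrac34r^2.\tag{3}$$

The following description of the flat planes is due to Eschenburg and Kerin.

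**Lemma 4.** *The field $V$ vanishes nowhere. Every plane that is $g$-orthogonal to $V$ and has $\kappa_g=0$ equals $\operatorname{span}(X,Y)$ at some core pair.*

*Proof.* The central element $Z=i\operatorname{diag}(1,1,-2)$ of $\mathfrak k$ satisfies $g(V,Z)=\frac34(1+|v_3|^2)>0$. In particular $V\ne0$.

For a flat plane, (1) gives $C_1=C_2=C_3=0$. Since $G/K$ has rank one, the plane has a basis $U,U'$ with $U'\in\mathfrak k$. If $U_{\mathfrak p}=0$, the plane is a Cartan subalgebra of $\mathfrak k$ and contains $Z$. This is impossible for a plane orthogonal to $V$.

So we may scale $U$ and choose $k$ such that $U_{\mathfrak p}=X$. Then $C_3=0$ forces $U'\in\mathbb RY$, and $C_1=0$ forces $U_{\mathfrak k}\in\operatorname{span}(Y,W)$. By (3), orthogonality to $V$ gives $r=0$. Thus $V=W$, and $U$ has no $W$-component. ∎

We describe nearby planes by
$$U=X+tW+N(a,c),\qquad U'=Y+mW+m'X'+N(0,b),\tag{4}$$
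where $t\in\mathbb R$ and $\nu=(a,b,c,m,m')\in\mathbb C^3\times\mathbb R^2$.

The map $(k,t,\nu)\mapsto\operatorname{span}(U,U')$ is a submersion to $\mathrm{Gr}_2(\mathfrak g)$ at $t=0$, $\nu=0$. Indeed, (4) omits only the $X'$-variation of $X$ and the $N(\cdot,0)$-variations of $Y$. These are supplied by moving $k$ in the directions $W$ and $N(\cdot,0)$.

Up to errors $O(|t||\nu|+|\nu|^2)$, we have
$$C_1=N(-3ia,0),\qquad C_2=2m'W+N(b,0),\qquad C_3=-2mX'+N(0,-3ic).$$
Therefore $\kappa_g(U,U')=\mathcal H(\nu)+o(|\nu|^2)$ as $(t,\nu)\to0$, where
$$\mathcal H(\nu)=\tfrac9{40}|a|^2+\tfrac58\left|b-\tfrac{6i}5a\right|^2+\tfrac9{16}|c|^2+\tfrac14m^2+\tfrac52m'^2.\tag{5}$$

### A Cheeger deformation

Let $H=i\operatorname{diag}(-1,-2,3)$ in the standard basis. For $0\le s\le1$ put
$$D_sU=U+s\,g(U,H)H,\qquad g_s=g(D_s^{-1}\cdot,\cdot).$$
This is a Cheeger deformation [C]. For $s>0$, the map $(A,\vartheta)\mapsto A\exp(\vartheta H)$ is a Riemannian submersion
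$$(G\times\mathbb R,\ g+s^{-1}d\vartheta^2)\to(G,g_s).$$
At $\vartheta=0$ the horizontal lift of $D_sU$ is $(U,s\,g(U,H))$. Hence
$$\kappa_{g_s}(D_sU,D_sU')\ge\kappa_g(U,U').\tag{6}$$

For any pair $(A,k)$, set $\lambda=s\,g(Y,H)=\frac{3s}4(1+|e_2^*f_1|^2)$ and
$$\Sigma(x,y)=A\exp(xX+yY)\exp(y\lambda H).$$
For $s>0$, this is the projection of the horizontal, totally geodesic, flat surface $(A\exp(xX+yY),\lambda y)$. So $\Sigma$ is totally geodesic for $g_s$, and its induced metric has constant coefficients. The same holds for $s=0$.

With $k_y=\exp(-y\lambda H)$, we have
$$\partial_x=D_s\operatorname{Ad}_{k_y}X,\qquad \partial_y=D_s\operatorname{Ad}_{k_y}Y,\qquad v(\Sigma(x,y))=k_y\exp(-xX-yY)\,v(A).\tag{7}$$
For any symmetric tensor $T$, the second fundamental form of $\Sigma$ in $g_s+\varepsilon T$ is $O(\varepsilon)$. The Gauss equation therefore gives
$$\frac d{d\varepsilon}\Big|_0\kappa_{g_s+\varepsilon T}(\partial_x,\partial_y)=\partial_x\partial_yT_{xy}-\tfrac12\partial_y^2T_{xx}-\tfrac12\partial_x^2T_{yy}.\tag{8}$$

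For one-forms write $\alpha\cdot\gamma=\alpha\otimes\gamma+\gamma\otimes\alpha$. The right side of (8) vanishes for $T=\alpha\cdot\gamma$ whenever $\Sigma^*\alpha$ has constant coefficients and $\Sigma^*\gamma$ is closed.

## 3. The perturbation

Let $\Pi$ be the orthogonal projection onto $\mathbb C^2=\operatorname{span}(e_1,e_2)$. Put $u=Ae_3=\sum u_je_j$ and $z=u_1\bar u_2$. Define smooth one-forms on $G$ by
$$\begin{aligned}\mu(U)&=e_1^*AUA^{-1}e_2,& \eta(U)&=\tfrac i2\,e_3^*AUA^{-1}e_3,\\ \Lambda(U)&=(2U_{\mathfrak k}+v^*U_{\mathfrak k}v)\,\Pi v,\qquad& \theta&=2(|u_2|^2-|u_1|^2)\operatorname{Im}(\bar z\,dz).\end{aligned}$$
The complex form $\mu$ and the real form $\eta$ are right-invariant. The form $\Lambda$ takes values in $\mathbb C^2$. The real form $\theta$ is pulled back from $G/K$.

Let $\xi$ be one of the two $\mathbb C^2$-valued forms
$$\text{(I)}\quad\xi=\mu e_1+\bar\mu e_2,\qquad\qquad\text{(II)}\quad\xi=\mu e_1.$$
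Choice (I) is used for Theorems 1 and 2, and choice (II) for Theorem 3.

For a one-form $\alpha$ write $\alpha^s=\alpha\circ D_s^{-1}$. Given $0<\tau\le1$, define
$$\Theta_s=-3\,d(\Pi v)-\Lambda^s,$$
$$h_s(U,U')=\operatorname{Re}\big(\xi^s(U)^*\Theta_s(U')+\xi^s(U')^*\Theta_s(U)\big)+\tau\,(\eta^s\cdot\theta)(U,U').$$
Define $L_s$ and $Q_s$ by
$$\kappa_{g_s+\varepsilon h_s}(D_sU,D_sU')=\kappa_{g_s}(D_sU,D_sU')+\varepsilon L_s(U,U')+\varepsilon^2Q_s(U,U')+O(\varepsilon^3).$$
They are smooth in all variables, including $s\in[0,1]$.

**Lemma 5.** *We have $L_s(X,Y)=O(r^3)$, uniformly in $(A,k)$ and $s$.*

*Proof.* Apply (8). By (7), the pullbacks of $\xi^s$ and $\eta^s$ to $\Sigma$ have constant coefficients. The pullback of $\theta$ is closed, because the projection of $\Sigma$ to $G/K$ depends only on $x$. The form $d(\Pi v)$ is closed as well.

It remains to consider $\Lambda^s$. We have $\Lambda^s(\partial_x)=0$ and
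$$\Lambda^s(\partial_y)=i\,k_y\big((-6+3r^2)\,v_1(x,y)f_1+3r^2\,v_2(x,y)f_2\big),$$
where $v_j(x,y)=f_j^*\exp(-xX-yY)v(A)$. Here $r$ is constant and $v_1(x,y)=e^{2iy}v_1(0,0)$. The first summand depends only on $y$, so it contributes a closed form. The second summand and its derivatives are $O(r^3)$. ∎

At a core pair define
$$\varphi=v_1\,\xi(X)^*f_2,\qquad \omega=\tfrac12d\theta(X,X'),\qquad\omega'=X\omega.$$
Here $k$ is held fixed, and $X,X'$ are regarded as left-invariant fields.

**Lemma 6.** *At a core pair, with $U,U'$ as in (4),*
$$Q_0(X,Y)=2|\varphi|^2+\tau^2\omega^2,$$
$$L_0(U,U')=\operatorname{Re}(\varphi a)-\tau\omega m-2\tau\omega'm'+O(t^2+|\nu|^2).$$
*Moreover, $h_0(W,X)=h_0(W,Y)=0$ there.*

*Proof.* Fix $k$ and work along the surface $A\exp(xX+yY)$, on which $r=0$. Along it,
$$X\varphi=0,\qquad Y\varphi=2i\varphi.$$

*Step 1: reduction to the connection.* Let $\nabla^\varepsilon$ be the connection of $g+\varepsilon h_0$. For $B,B'\in\{X,Y\}$ we have $\nabla_BB'=0$. Since the Koszul formula is linear in the metric,
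$$(g+\varepsilon h_0)(\nabla^\varepsilon_BB',\cdot)=\varepsilon\beta_{BB'}$$
for covectors $\beta_{BB'}$ independent of $\varepsilon$. Let $\dot R$ be the first variation of the curvature tensor. As $[X,Y]=0$, the definition of curvature gives
$$\begin{aligned}Q_0(X,Y)&=|\beta_{XY}|_g^2-g(\beta_{XX},\beta_{YY}),\\ \dot R(X,Y,Y,\cdot)&=\nabla_X\beta_{YY}-\nabla_Y\beta_{XY},\\ \dot R(Y,X,X,\cdot)&=\nabla_Y\beta_{XX}-\nabla_X\beta_{XY}.\end{aligned}\tag{9}$$
If $\alpha(X)$ and $\alpha(Y)$ are constant on the surface, a summand $\alpha\cdot\gamma$ of $h_0$ contributes the following to $2\beta_{BB'}$:
$$\begin{aligned}&\alpha(B)\,d\gamma(B',\cdot)+\alpha(B')\,d\gamma(B,\cdot)+\gamma(B)\,d\alpha(B',\cdot)+\gamma(B')\,d\alpha(B,\cdot)\\&\qquad+\big(B\gamma(B')+B'\gamma(B)\big)\,\alpha.\end{aligned}\tag{10}$$

*Step 2: the term containing $\Theta=\Theta_0$.* We have
$$\Theta(U)=U_{\mathfrak k}\Pi v-(v^*U_{\mathfrak k}v)\Pi v+3\Pi U_{\mathfrak p}v.$$
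Thus $\Theta(X)=3v_3f_2$ and $\Theta(Y)=3iv_2f_2+O(r^2)$. Where $r=0$, the form $\Theta$ vanishes on $X,X',W,Y$, and $\Theta(N(a,b))=av_1f_2$.

Where $r=0$, the derivatives of $v$ along $X,X',W$ vanish, while
$$Yv_1=2iv_1,\qquad N(a,b)v_2=-av_1,\qquad N(a,b)v_3=-bv_1.$$
It follows that
$$\begin{aligned}d\Theta(Y,N(a,b))&=(2i+3i-3i)\,av_1f_2=2i\,av_1f_2,\\ d\Theta(X,N(a,b))&=(0+3-1)\,bv_1f_2=2\,bv_1f_2.\end{aligned}$$
Also $d\Theta$ vanishes on pairs from $\operatorname{span}(X,X',W,Y)$. Finally $\xi(Y)=0$, since $AYA^{-1}$ is diagonal.

*Step 3: the term $\eta\cdot\theta$.* Along the surface, $\eta=\frac13\langle Y,\cdot\rangle$. It is parallel there, with $\eta(Y)=1$. For $B\in\{X,Y\}$ we have $d\eta(B,\cdot)=\eta([B,\cdot])=0$.

Both $\theta$ and $d\theta$ annihilate $\mathfrak k$, and $\theta(X)$ is independent of $y$. At a core pair, $du(N(a,b))$ is a multiple of $e_3$. Since $\theta$ involves only $u_1$ and $u_2$, this gives $d\theta(X,N(a,b))=0$.

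In particular, $\eta(W)=\theta(W)=0$. Together with Step 2, this proves the last assertion of the lemma.

*Step 4: assembling the terms.* By (10), $\beta_{YY}=0$. The covector $\beta_{XY}$ vanishes on $X,Y,W$, and
$$\beta_{XY}(N(a,b))=\operatorname{Re}(i\varphi a),\qquad\beta_{XY}(X')=\tau\omega.$$
Further, $\beta_{XX}=\tilde\beta+\tau X(\theta(X))\,\eta$, where $\tilde\beta$ vanishes on $X,X',W,Y$ and
$$\tilde\beta(N(a,b))=2\operatorname{Re}(\varphi b).$$
The second summand of $\beta_{XX}$ is annihilated by $\nabla_Y$.

Since $|N(a,0)|_g^2=\frac12|a|^2$ and $|X'|_g=1$, the formula for $Q_0$ follows from (9). Using (2), we also obtain
$$\begin{aligned}\dot R(X,Y,Y,N(a,c))&=\left(2-\tfrac32\right)\operatorname{Re}(\varphi a)=\tfrac12\operatorname{Re}(\varphi a),\\ \dot R(X,Y,Y,W)&=0,\\ \dot R(Y,X,X,N(0,b))&=\left(4-\tfrac92+\tfrac12\right)\operatorname{Re}(i\varphi b)=0,\\ \dot R(Y,X,X,W)&=-\tfrac12\tau\omega,\\ \dot R(Y,X,X,X')&=-\tau\omega'.\end{aligned}$$
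The constant term of $L_0(U,U')$ is zero by Lemma 5. Its linear term is
$$2\dot R(X,Y,Y,U-X)+2\dot R(Y,X,X,U'-Y),$$
which is the stated expression. ∎

**Lemma 7.** *At a core pair with $\mu(X)=0$, we have $\omega=-1$ and $\omega'=0$.*

*Proof.* The matrix $AXA^{-1}$ annihilates $e_3$ and has zero $(1,2)$-entry. So it equals $\pm i\operatorname{diag}(1,-1,0)$. We have $u_3=0$ and $u^*AXA^{-1}u=0$, which give $|u_1|^2=|u_2|^2=\frac12$. Moreover,
$$du(X)=\pm i(u_1,-u_2,0),\qquad du(X')=i\,du(X).$$
Hence $d(|u_2|^2-|u_1|^2)$ takes the values $0$ and $\pm2$ on $X$ and $X'$, while $\operatorname{Im}(\bar z\,dz(X))=\pm\frac12$. This gives $d\theta(X,X')=-2$, so $\omega=-1$. The hypotheses persist along $A\exp(xX)$, so $\omega'=0$. ∎

Write $x_\pm=\max(\pm x,0)$, and put
$$F=\omega^2-2\omega_+^2-\omega'^2.$$
This is a continuous function on the core pairs. It is independent of $\tau$, and it equals $1$ wherever $\mu(X)=0$.

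With $C_0=\max|\omega|$, we have the elementary inequalities
$$\begin{aligned}\varepsilon\operatorname{Re}(\varphi a)&\ge-\tfrac16|a|^2-\tfrac32\varepsilon^2|\varphi|^2,\\ -2\varepsilon\tau\omega'm'&\ge-m'^2-\varepsilon^2\tau^2\omega'^2,\\ -\varepsilon\tau\omega m&\ge-\tfrac18m^2-2\varepsilon^2\tau^2\omega_+^2-C_0\varepsilon m_-\end{aligned}$$
for $\varepsilon>0$. Since $\frac9{40}>\frac16$, they combine with (5) to give an absolute constant $\gamma_0>0$ such that
$$\begin{aligned}&\mathcal H(\nu)+\varepsilon\big(\operatorname{Re}(\varphi a)-\tau\omega m-2\tau\omega'm'\big)+\varepsilon^2\big(2|\varphi|^2+\tau^2\omega^2\big)\\&\qquad\ge\gamma_0|\nu|^2+\tfrac1{16}m^2+\varepsilon^2\left(\tfrac12|\varphi|^2+\tau^2F\right)-C_0\varepsilon m_-.\end{aligned}\tag{11}$$

## 4. Positive curvature

Call a Killing field *good* for a metric on $G$ if it vanishes nowhere and every plane orthogonal to it has positive curvature. By compactness, this is an open condition on the Killing field. If a good field generates a circle action, the quotient has positive curvature by O'Neill's formula.

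### 4.1. The metric for Theorems 1 and 2

Use choice (I). At a core pair, $(v,f_2)$ is a unitary basis of $\mathbb C^2$. Thus $|\varphi|^2=|\xi(X)|^2-|\xi(X)^*v|^2$, which gives
$$\tfrac12|\varphi|^2=\tfrac12|\mu(X)|^2-\chi,\qquad \chi=\operatorname{Re}\big(w_1\bar w_2\,\overline{\mu(X)}^{\,2}\big).\tag{12}$$
The Cheeger deformation allows us to cancel $\chi$. For $s>0$ define
$$\lambda_s=\tfrac{3s}4(1+|w_2|^2),\qquad \hat h_s=2\lambda_s^{-2}\operatorname{Re}\big(w_1\bar w_2\;\overline{\mu^s}\otimes\overline{\mu^s}\big).$$
On the surface $\Sigma$ through a core pair, $\lambda_s$ equals the constant $\lambda$, and $\mu^s(\partial_y)=0$. By (7), $w_1\bar w_2$ is a constant multiple of $e^{-i\lambda y}$. So (8) gives, at every core pair,
$$\frac d{d\varepsilon}\Big|_0\kappa_{g_s+\varepsilon\hat h_s}(D_sX,D_sY)=\chi.\tag{13}$$

Recall that $F=1$ where $\mu(X)=0$. By compactness, we can fix $\tau\in(0,1]$ and $\gamma_1\in(0,\gamma_0]$ such that
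$$\tfrac12|\mu(X)|^2+\tau^2F\ge\gamma_1\quad\text{at all core pairs.}\tag{14}$$

**Proposition 8.** *For every sufficiently small $s>0$, the field $V$ is good for*
$$g_{s,\varepsilon}=g_s+\varepsilon h_s+\varepsilon^2\hat h_s$$
*for all sufficiently small $\varepsilon>0$. These metrics are invariant under the two-torus of actions with weights $p=(n+l,n-l,0)$, $q=(2l,-2l,2n)$.*

*Proof.* Under an action with weights $(p,q)$, the objects $g_s$, $D_s$, $\eta$ and $\theta$ are invariant. The form $\mu$ has weight $p_1-p_2$. Both $w_j$ and $e_j^*\Theta_s$ have weight $q_j-p_3$, for $j=1,2$. For the stated torus, $\mu$ has weight $2l$, and the other two weights are $2l$ and $-2l$. Hence $h_s$ and $\hat h_s$ are invariant. In particular, $V$ is a Killing field.

Fix $s>0$. Suppose that, along a sequence $\varepsilon\to0^+$, there are planes $P_\varepsilon$ that are $g_{s,\varepsilon}$-orthogonal to $V$ and have nonpositive curvature. We derive a contradiction when $s$ is small.

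Pass to a subsequence converging to a plane $P$. By (6), the plane $D_s^{-1}P$ is $g$-flat. It is also $g$-orthogonal to $V$. By Lemma 4 it is $\operatorname{span}(X,Y)$ at a core pair. We may therefore write
$$P_\varepsilon=\operatorname{span}(D_sU,D_sU'),$$
with $U,U'$ as in (4), where $(A,k)$ tends to that core pair and $r,t,\nu\to0$.

Put $\rho=\varepsilon+|\nu|$. In what follows, the constants in $O(\cdot)$ are independent of $s$ and of the sequence, and the estimates hold for all sufficiently late terms. The symbol $o(\cdot)$ refers to the limit along the sequence, with $s$ fixed.

*Orthogonality.* By the last assertion of Lemma 6, both $h_s(V,D_sU)$ and $h_s(V,D_sU')$ are $O(s)+o(1)$. Since $g_s(V,D_s\,\cdot)=g(V,\cdot)$, equation (3) turns the orthogonality conditions into
$$\begin{aligned}0&=\tfrac12t+O(r^2)+o(|t|+|\nu|)+O(s\varepsilon)+o(\varepsilon),\\ 0&=\tfrac12m-\tfrac34r^2+o(|\nu|)+O(s\varepsilon)+o(\varepsilon).\end{aligned}$$
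Consequently
$$r^2=O(\rho),\qquad t=O(\rho),\qquad m_-\le O(s\varepsilon)+o(\rho).\tag{15}$$

*Curvature.* Evaluate $\varphi,\omega,\omega',\chi$ and $F$ at the limiting core pair. We expand $\kappa_{g_{s,\varepsilon}}(D_sU,D_sU')$ in $\varepsilon$ through second order. The remainder is $o(\varepsilon^2)$.

By (5) and (6), the term of order zero is at least $\mathcal H(\nu)-o(\rho^2)$.

The coefficient of $\varepsilon$ is $L_s(U,U')$, which we expand in $(t,\nu)$. Its constant term is $O(r^3)=o(\rho)$, by Lemma 5 and (15). Its linear coefficients differ from those in Lemma 6 by $O(s)+o(1)$. Thus
$$L_s(U,U')=\operatorname{Re}(\varphi a)-\tau\omega m-2\tau\omega'm'+O(s\rho)+o(\rho).$$

By Lemma 6 and (13), the coefficient of $\varepsilon^2$ is
$$2|\varphi|^2+\tau^2\omega^2+\chi+O(s)+o(1).$$
The tensor $\hat h_s$ is unbounded as $s\to0$. However, (13) is exact, so $\hat h_s$ contributes only $\chi+o(1)$ for fixed $s$.

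Now (11), (12), (14) and (15) give
$$\kappa_{g_{s,\varepsilon}}(D_sU,D_sU')\ge\gamma_1(|\nu|^2+\varepsilon^2)-Cs\rho^2-o(\rho^2)\ge\left(\tfrac12\gamma_1-Cs-o(1)\right)\rho^2,$$
where $C$ is independent of $s$ and of the sequence. If $Cs<\gamma_1/2$, the right side is eventually positive. This is the required contradiction. ∎

**Proof of Theorem 1 and of the curvature assertion in Theorem 2.** Fix one metric from Proposition 8. The field $V$ has parameters $(n,l)=(1,0)$ and is good. This proves Theorem 1. By openness and scaling, there is $\delta>0$ such that the field with parameters $(n,l)$ is good whenever $|l|<\delta n$.

It remains to check freeness. The gcds in the freeness criterion are
$$\gcd(n-l,n+l),\quad\gcd(n+3l,n-3l),\quad\gcd(n+3l,n+l),\quad\gcd(n-l,n-3l).$$
All of them equal $1$ when $\gcd(n,l)=1$, $n+l$ is odd and $3\nmid n$. ∎

### 4.2. Proof of Theorem 3

Use choice (II), $s=0$, and the metric $g+\varepsilon h_0$. It is invariant whenever $p_1-p_2=q_1-p_3$. It is therefore invariant under the three-torus of actions in Theorem 3. At core pairs we now have $|\varphi|^2=|\mu(X)|^2|w_2|^2$ and $|w_1|^2+|w_2|^2=1$.

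The nonnegative function $|\varphi|^2+|w_1|^4$ can vanish only where $\mu(X)=0$. So we can fix $\tau$ such that
$$\tfrac12|\varphi|^2+\tfrac12|w_1|^4+\tau^2F>0\quad\text{at all core pairs.}\tag{16}$$

The field with parameters $(n,l,j)=(1,\varepsilon,0)$ is $V+\varepsilon V_1$, where
$$V_1=i\big(A^{-1}\operatorname{diag}(-1,1,0)A-\operatorname{diag}(-2,0,2)\big).$$
At a core pair, $g(V_1,Y)=-\frac32|w_1|^2$.

We claim that $V+\varepsilon V_1$ is good for $g+\varepsilon h_0$ for all small $\varepsilon>0$. If not, take a sequence of orthogonal planes of nonpositive curvature, as in Proposition 8. A subsequence again converges to $\operatorname{span}(X,Y)$ at a core pair. The orthogonality conditions now give
$$m=\tfrac32r^2+3\varepsilon|w_1|^2+o(\rho),\qquad t=O(\rho).$$
In particular,
$$r^2=O(\rho),\qquad m_-=o(\rho),\qquad \tfrac1{16}m^2\ge\tfrac12\varepsilon^2|w_1|^4-o(\rho^2).$$
As before, (5) and Lemmas 5 and 6 show that the curvature equals the left side of (11) up to $o(\rho^2)$. It is therefore at least
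$$\gamma_0|\nu|^2+\varepsilon^2\left(\tfrac12|\varphi|^2+\tfrac12|w_1|^4+\tau^2F\right)-o(\rho^2).$$
By (16) this is eventually positive, which proves the claim.

Let $\mathcal O$ be the set of real triples whose field is good for some metric invariant under the three-torus. It is an open cone, and it contains $(1,\varepsilon,0)$ for all small $\varepsilon>0$. This proves the curvature assertion.

To find free actions, choose an integer point $(n_0,l_0,j_0)\in\mathcal O$ with $0<j_0<l_0<n_0$. For any positive multiple $T$ of $2l_0j_0(4l_0+j_0)$, put
$$(n,l,j)=(Tn_0+1,\ Tl_0,\ Tj_0).$$
This point lies in $\mathcal O$ for large $T$.

Suppose a prime divides $p_1-q_i$ and $p_2-q_{i'}$ with $i\ne i'$. Then it divides $p_3-q_{i''}$, where $i''$ is the remaining index. If $i''=1$ or $2$, it divides $2l$ or $j$. If $i''=3$, subtracting the first two numbers shows that it divides $j$ or $4l+j$. In every case it divides $T$. But $p_1-q_i\equiv\pm1\pmod T$, a contradiction. So the action is free.

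Finally, $q_2\in[\min p,\max p]$ and $p_3\in[\min q,\max q]$, so (E) fails. ∎

## 5. The examples are topologically new

Let $\sigma_i$ denote the elementary symmetric polynomials, and put
$$R=\sigma_2(p)-\sigma_2(q),\qquad S=\sigma_3(p)-\sigma_3(q).$$
We use the following results of Eschenburg and Kruggel [E, Kr], collected in [CEZ].

* An Eschenburg space is simply connected, with $H^2=\mathbb Zx$ and $H^3=0$. The group $H^4$ is cyclic of odd order $|R|$, generated by $x^2$.
* Its first Pontryagin class is $2(\sigma_1(p)^2-3\sigma_2(p))x^2$.
* The self-linking number of $x^2$ is $\pm S^{-1}/R\in\mathbb Q/\mathbb Z$, where $S^{-1}$ is the inverse modulo $R$.

Thus $|R|$ and $\pm S\bmod R$ are homotopy invariants. The first Pontryagin class is a homeomorphism invariant of these spaces, because $H^4$ has odd order and $BO\to B\mathrm{Top}$ is $7$-connected after inverting $2$.

Suppose (E) holds. Using the symmetries listed in Section 1, and a real translation making both sums zero, we can write
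$$p=(a_1-c,\ a_2-c,\ a_3-c),\qquad q=(-c-d,\ -c,\ 2c+d).$$
Here $1\le a_1\le a_2\le a_3$ and $d\ge0$ are integers, and $a_1+a_2+a_3=3c$. Then
$$R=\sigma_2(a)+3cd+d^2\ \ge\ \max\{3,\ c(a_1+a_2)+3cd\}.\tag{17}$$
For $E_0$ we have $R=1$. So $E_0$ has the cohomology ring of $S^2\times S^5$, and it is not homotopy equivalent to a space satisfying (E).

For $M_{n,l}$ we have $R=n^2+3l^2$.

**Proposition 9.** *If $0<l<n$ and $R=n^2+3l^2$ is a sufficiently large prime, then $M_{n,l}$ is not homeomorphic to any Eschenburg space satisfying* (E).

*Proof.* Let $\zeta=e^{2\pi i/3}$. To a pair $(p,q)$ associate the Eisenstein integers
$$P=p_3+p_1\zeta+p_2\zeta^2,\qquad Q=q_3+q_1\zeta+q_2\zeta^2.$$
They determine $(p,q)$ up to a common translation. Permutations of a triple act by conjugation and by multiplication by powers of $\zeta$. The identities
$$|P|^2=\sigma_1^2-3\sigma_2,\qquad P^3+\bar P^3=2\sigma_1^3-9\sigma_1\sigma_2+27\sigma_3$$
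give
$$|Q|^2-|P|^2=3R,\qquad 27S\equiv P^3+\bar P^3-Q^3-\bar Q^3\pmod R.\tag{18}$$

Put $\varpi=n+l\sqrt{-3}$, a prime of norm $R$. After exchanging $p_1$ and $p_2$, the space $M_{n,l}$ has $(P,Q)=(-\varpi,2\varpi)$. In particular, its first Pontryagin class vanishes.

Suppose it is homeomorphic to a space satisfying (E), normalized as above, with associated numbers $P',Q'$. That space has the same $R$ and vanishing first Pontryagin class. Hence, for some integer $J\ge0$,
$$|P'|^2=JR,\qquad |Q'|^2=(J+3)R.$$

We first bound $J$. Assume $J\ge1$. The normal form gives
$$|P'|\le3c,\qquad |Q'|\le2|P'|\le6c,\qquad |\operatorname{Im}P'|\le a_1+a_2,\qquad|\operatorname{Im}Q'|\le d.$$
By (17), both $|\operatorname{Im}(P'Q')|$ and $|\operatorname{Im}(P'\bar Q')|$ are at most $3cd+6c(a_1+a_2)\le6R$.

For any $J\geq 0$, after conjugating $P'$ or $Q'$ if necessary, we can write
$$P'=\alpha\varpi,\qquad Q'=\beta\varpi,$$
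where $\alpha,\beta\in\mathbb Z[\zeta]$ have norms $J$ and $J+3$. For $J\ge1$, the preceding bound gives $|\operatorname{Im}(\alpha\bar\beta)|\le6$. Therefore
$$0<(2J+3)^2-\big(2\operatorname{Re}(\alpha\bar\beta)\big)^2=9+4\big(\operatorname{Im}(\alpha\bar\beta)\big)^2\le153.$$
Since $2\operatorname{Re}(\alpha\bar\beta)$ is an integer, this difference of squares is at least $4J+5$. Hence $J\le37$. So $(\alpha,\beta)$ lies in a finite set independent of $R$.

Now compare the linking forms. Reduce (18) modulo $\bar\varpi$, where $\varpi$ is invertible. This gives $\alpha^3-\beta^3\equiv\pm9\pmod{\bar\varpi}$. Since the left side is bounded, for large $R$ we obtain
$$\alpha^3-\beta^3=\pm9.$$

The three factors $\alpha-\zeta^i\beta$ are congruent modulo the prime $1-\zeta$, and their norms have product $81$. Their norms are therefore $3,3,9$ in some order. The sum of these norms is $3(|\alpha|^2+|\beta|^2)=3(2J+3)$, so $J=1$.

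Thus $\alpha$ is a unit and $\beta$ is twice a unit. The equation $\alpha^3-\beta^3=\pm9$ then gives
$$(\alpha,\beta)=\pm(-\zeta^i,2\zeta^{i'})$$
for some $i,i'$. So the two pairs of weights agree up to the symmetries of Section 1, all of which preserve (E). But the weights of $M_{n,l}$ violate (E), since $2l\in[0,n+l]$ and $0\in[-2l,2n]$. This is a contradiction. ∎

**End of the proof of Theorem 2.** By Hecke's theorem [H], a primitive positive definite binary quadratic form represents infinitely many primes at integer points of any open sector. So there are infinitely many primes $R=n^2+3l^2$ with $0<l<\min(\delta,1)\,n$.

For such a prime $R>3$, the conditions $\gcd(n,l)=1$, $n+l$ odd and $3\nmid n$ hold automatically. The corresponding manifolds $M_{n,l}$ admit positive curvature by Section 4.1. Different primes give different groups $H^4$, and Proposition 9 applies to all but finitely many of them. ∎

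## References

[BH] S. Brendle and P.-K. Hung, *A metric on $S^2\times S^2$ with positive sectional curvature*, arXiv:2608.19068.

[C] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973), 623–628.

[CEZ] T. Chinburg, C. Escher and W. Ziller, *Topological properties of Eschenburg spaces and 3-Sasakian manifolds*, Math. Ann. 339 (2007); arXiv:math/0412370.

[DJ] J. DeVito and P. Johnson, *Curvature on Eschenburg spaces*, arXiv:2306.15510.

[DS] J. DeVito and E. Sherman, *Quasi-positive curvature on Bazaikin spaces*, Ann. Global Anal. Geom. (2022).

[DW] J. DeVito and J. West, *Almost positively curved generalized Eschenburg spaces*, arXiv:2511.17751.

[E] J.-H. Eschenburg, *New examples of manifolds with strictly positive curvature*, Invent. Math. 66 (1982), 469–480.

[GFL] Guo, Fang and Lu, *A metric with positive sectional curvature on $S^2\times S^3$*, arXiv:2608.22133.

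[H] E. Hecke, *Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II*, Math. Z. 6 (1920), 11–51.

[K] M. Kerin, *On the curvature of biquotients*, arXiv:0809.4771.

[Kr] B. Kruggel, *Homeomorphism and diffeomorphism classification of Eschenburg spaces*, Q. J. Math. 56 (2005).

[S] M. Strake, *Curvature increasing metric variations*, Math. Ann. 276 (1987).

[W] B. Wilking, *Manifolds with positive sectional curvature almost everywhere*, Invent. Math. 148 (2002), 117–141.
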